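\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\up}{f^{\uparrow}}
\newcommand{\dn}{f^{\downarrow}}

\title{Crowned cusps and uniform intervals of left-orderable surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $r$-surgery on any nontrivial knot in $S^3$ has left-orderable fundamental group for every rational $r\in(-1/2,1/2)$. For fibered knots the same holds on $(-1,1)$, and the trefoils show that no larger interval works for all of them. Both results come from a criterion for integral homology solid tori with a taut foliation that has a Seifert surface as a leaf and meets the boundary in circles. The foliation arranges the boundary components of the universal cover in a circularly ordered tree. We fold this tree along the filling slope and reorder its branches to make the filled group act on a totally ordered set. As an application, a hyperbolic fibered knot with fractional Dehn twist coefficient $c>0$ has left-orderable $r$-surgery for all $r<1/(2c)$.
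\end{abstract}

\section{Introduction}

We construct left-orderable Dehn fillings on both sides of the longitudinal slope, starting from a taut foliation that contains a Seifert surface. For knots in $S^3$ the construction needs no hypothesis on the knot, and it gives an interval that does not depend on the knot.

\medskip

The $L$-space conjecture \cite{bgw} predicts that an irreducible rational homology sphere has left-orderable fundamental group exactly when it is not an $L$-space, and exactly when it has a coorientable taut foliation. No surgery of slope $|r|<1$ on a nontrivial knot in $S^3$ is an $L$-space \cite{os}. Li--Roberts \cite{lr} found taut foliations for all slopes in some interval around zero. To our knowledge, the analogous statement for left-orderability was open, even for fibered knots and for knots of genus one.

\medskip

Most known intervals come from $SL_2(\mathbb R)$-representations. Culler--Dunfield \cite{cud}, Herald--Zhang \cite{hz} and Gao \cite{gao} obtain them from suitable roots of the Alexander polynomial or real places of the trace field. Wang \cite{wang} considers a free genus-one Seifert surface which is not a fiber and caps off to the unique JSJ torus of an irreducible longitudinal filling. He obtains a one-sided interval of unspecified length when the complementary piece is Seifert-fibered, or hyperbolic with a real place.

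\medskip

Other results use foliations and flows. Zung \cite{zung} and Zhao \cite{zhao} treat pseudo-Anosov mapping tori with coorientable invariant foliations. The closest result for arbitrary knots is due to Boyer--Gordon--Hu \cite{jsj}. They show that $p/q$-surgery with $|p|\le2$ is left-orderable, apart from at most four slopes, all of absolute value at least $1/2$.

\medskip

Write $S^3_r(K)$ for $r$-surgery on $K$. We call a manifold left-orderable if its fundamental group is nontrivial and left-orderable.

\begin{theorem}\label{thm:main}
For every nontrivial knot $K\subset S^3$ and every rational $r$ with $|r|<1/2$, the manifold $S^3_r(K)$ is left-orderable.
\end{theorem}

\begin{theorem}\label{thm:fibered}
Let $K\subset S^3$ be a nontrivial fibered knot. Then $S^3_r(K)$ is left-orderable for every rational $r$ with $|r|<1$. If $K$ is hyperbolic with fractional Dehn twist coefficient $c>0$, this holds for every rational $r<1/(2c)$.
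\end{theorem}

Both theorems follow from a more general one. Let $M$ be an integral homology solid torus with meridian--longitude basis $(\mu,\ell)$, and let $\Delta$ denote the distance between slopes.

\begin{definition}
A cooriented foliation of $M$ is \emph{longitudinal} if it is transverse to $\partial M$ and meets it in circles, every leaf meets $\partial M$, and one leaf is a Seifert surface.
\end{definition}

\begin{theorem}\label{thm:general}
Let $M$ be a compact, orientable, irreducible integral homology solid torus with incompressible boundary. Suppose that $M$ has a longitudinal foliation and that its peripheral subgroup is malnormal. Then there is a slope $\delta\ne\ell$ such that $\pi_1(M(\alpha))$ has a nontrivial left-orderable quotient whenever
\[
\Delta(\alpha,\delta)>\max\{2,\Delta(\alpha,\ell)\}.
\]
In particular, all fillings of sufficiently small nonzero slope, of either sign, are left-orderable.
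\end{theorem}

Every nontrivial knot exterior in $S^3$ has a longitudinal foliation, by Gabai \cite{gabai}. For these manifolds, which include all the examples in \cite{wang}, Theorem~\ref{thm:main} removes every hypothesis from Wang's orderability theorem and makes the interval two-sided and uniform. For other homology solid tori our hypotheses differ from his, and we do not claim to recover all his cases. We also make no claim about the holonomy extension locus.

\medskip

The proof has two main steps. The first produces $\delta$, together with a tree structure on the boundary components of $\widetilde M$. This plays the role of the degeneracy slope and stable lamination of Gabai--Mosher \cite{mosher}, but we construct it directly, adapting the leftmost sections of Thurston and Calegari--Dunfield \cite{cd}.

The second step reorders the branches of the tree. Calegari--Dunfield's flipping \cite{cd} and Boyer--Gordon--Hu's recalibration \cite{recal} do this to produce actions on the circle. For most slopes, the rotation that would kill the Euler class sends different branches to the same place. Our main new idea is to work on the line and break these ties in a way that does not commute with the unit translation. This removes all arithmetic conditions on the slope.

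\medskip

With \cite{lr}, Theorem~\ref{thm:main} verifies the whole $L$-space conjecture for sufficiently small surgeries on every knot. The conjecturally optimal interval for all knots is $(-1,1)$. We do not reach it for nonfibered knots, and Section~\ref{sec:examples} isolates the obstruction.

\subsection{Outline of the paper}

Section~\ref{sec:background} recalls leaf spaces and defines orderings and crowns. Section~\ref{sec:order} constructs an ordering, and Section~\ref{sec:crown} constructs a crown. Section~\ref{sec:fill} turns these into orders on the filled groups and proves the three theorems. Section~\ref{sec:examples} gives examples and questions.

\section{Background}\label{sec:background}

\subsection{Cusps and leaf spaces}

Let $M$ be as in Theorem~\ref{thm:general}, with foliation $\mathcal F$ and Seifert leaf $S$. Put $\Gamma=\pi_1(M)$ and $P=\pi_1(\partial M)$. Let $\phi:\Gamma\to\Z$ be the abelianization, with $\phi(\mu)=1$, and coorient $\mathcal F$ so that $\mu$ is a positive transversal. Since $M$ is aspherical, $H^2(\Gamma;\Z)=0$.

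A \emph{cusp} is a component of $\partial\widetilde M$, and $V$ is the set of cusps. The stabilizer $P_v$ of a cusp is conjugate to $P$, and each $\gamma\in P$ has a well-defined conjugate $\gamma_v\in P_v$. Malnormality says that no nontrivial element fixes two cusps. For a nontrivial knot in $S^3$, it holds unless the knot is a torus, cable or composite knot \cite{hw}.

Gabai \cite[Theorem 3.1]{gabai} proved that a minimal genus Seifert surface of a nontrivial knot in $S^3$ is a leaf of a taut finite depth foliation meeting the boundary in circles. This foliation is longitudinal. Otherwise the leaves missing the boundary would form a nonempty closed set containing a closed leaf. That leaf would separate, contradicting tautness.

\medskip

We use the following standard facts; see \cite{cal,rss}. Since $\mathcal F$ is taut, its lifted leaves are simply connected and no transversal in $\widetilde M$ meets a leaf twice. The leaf space is a simply connected oriented $1$-manifold, possibly non-Hausdorff. Write $\lambda<\lambda'$ if a positive transversal runs from $\lambda$ to $\lambda'$.

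For each leaf $\lambda$, adjoin the \emph{germs} $\lambda^+$ and $\lambda^-$ of the open intervals just above and just below it. Distinct leaves share a germ exactly when they are nonseparated. We call leaves and germs \emph{levels}. They form an order tree $L$, in which finitely many levels span a finite tree. Two levels are joined by a unique reduced path, made of finitely many monotone segments. It changes direction only at \emph{corners}, where it passes from a leaf through a germ to another leaf with that germ.

The leaves meeting a cusp $v$ form an open interval, and each meets $v$ in one line. Let $L_v$ consist of these leaves and their germs. The element $\ell_v$ fixes $L_v$ pointwise, and $\mu_v$ translates it upward. Fix a lift $S_0$ of $S$, and give $gS_0$ the \emph{height} $\phi(g)$. Along a positive transversal, successive lifts of $S$ have successive heights. Hence distinct lifts of equal height are incomparable. Also $L_v$ contains exactly one lift $S_k(v)$ of each height $k$, and so has no upper or lower bound in $L$.

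For a level $\nu$, put $V_\nu=\{v:\nu\in L_v\}$. The boundary lines of an oriented simply connected surface are circularly ordered. The order of three cusps is unchanged in nearby leaves, so it is the same in all leaves that meet all three. Thus each $V_\nu$ is circularly ordered, and $V_\nu\setminus\{v\}$ is linearly ordered for $v\in V_\nu$. Two disjoint subsets of a circularly ordered set are \emph{linked} if four points alternate between them.

\begin{lemma}\label{lem:leaf}
Orient the leaves suitably.
\begin{enumerate}
\item If $\lambda\in L_v$ is a leaf, then $V_\lambda\setminus\{v\}$ is nonempty, and its $\ell_v$-orbits are increasing and unbounded in both directions.
\item If distinct leaves $\lambda,\lambda'$ share a germ $\eta$, then $V_\lambda$ and $V_{\lambda'}$ are disjoint and unlinked in $V_\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\lambda$ had only one boundary line, its image in $M$ would be a half-open annulus. But leafwise distance to $\partial M$ is bounded, by compactness. Now join $v$ to two other cusps by arcs in $\lambda$. A large power of $\ell_v$ moves one arc off the other and past it. This proves (1).

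For (2), the sets are disjoint because $\lambda$ and $\lambda'$ are incomparable. A compact arc in $\lambda$ and one in $\lambda'$ push to disjoint arcs in a common nearby leaf, so their endpoints are unlinked.
\end{proof}

\subsection{Left-orderability}

A group of automorphisms of a totally ordered set is left-orderable. By \cite[Theorem 1.1]{brw}, a compact, orientable, irreducible $3$-manifold is left-orderable if its group has a nontrivial left-orderable quotient. The manifold $S^3_r(K)$ is irreducible when $K$ is nontrivial and $|r|<1$, by \cite{gl87} and \cite{gabai}.

The next lemma is a variant of an argument in \cite{jsj}.

\begin{lemma}\label{lem:satellite}
Let $K$ be a satellite with companion $J$ and winding number $m\ge1$. If $S^3_{r/m^2}(J)$ is left-orderable, then $\pi_1(S^3_r(K))$ has a nontrivial left-orderable quotient.
\end{lemma}

\begin{proof}
Write the exterior of $K$ as $E(J)\cup Y$. The group $H_1(Y)$ is free on $\mu$ and $\ell_J$, with $\mu_J=m\mu$ and $\ell=m\ell_J$. Map it to $\mathbb Q$ by $\mu\mapsto1$ and $\ell_J\mapsto-r/m$. This kills the slope $r$ of $K$, and its kernel on $\partial E(J)$ is generated by the slope $r/m^2$.

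The peripheral subgroup of $J$ has cyclic image in $G=\pi_1(S^3_{r/m^2}(J))$. That image normally generates the torsion-free group $G$, so it is infinite. Hence $\pi_1(S^3_r(K))$ maps nontrivially to $G*_{\Z}\mathbb Q$. An amalgam of left-orderable groups over a cyclic subgroup is left-orderable \cite[Corollary 5.3]{bg}.
\end{proof}

\subsection{Orderings and crowns}

\begin{definition}
An \emph{ordering of the cusps} is a totally ordered set $X$ with the following structure. It has an increasing automorphism $x\mapsto x+1$ whose orbits are unbounded in both directions, with $X/\Z=V$. It also has an order-preserving action of $\Gamma$ that commutes with this shift and covers the action on $V$.
\end{definition}

An ordering makes $V$ circularly ordered. It orders $V\setminus\{v\}$ linearly, by lifting to $(x,x+1)$ with $x$ over $v$.

\begin{definition}
Given maps $\pi_v:V\setminus\{v\}\to\Z$, define the \emph{turn} $t_v(u,w)=\pi_v(w)-\pi_v(u)$, and set it to $0$ if $v\in\{u,w\}$. A turn is \emph{large} if its absolute value is at least $2$. The maps form a \emph{crown of slope $\delta$} if they are nondecreasing and satisfy the following.
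\begin{itemize}
\item[(C1)] Turns are $\Gamma$-invariant. For $\gamma\in P$ and $u\neq v$, the turn $t_v(u,\gamma_vu)$ is the intersection number $\gamma\cdot\delta$, for a fixed orientation of $\partial M$.
\item[(C2)] For distinct $u,v,w$, at most one of $t_u(v,w)$, $t_v(u,w)$, $t_w(u,v)$ is nonzero.
\item[(C3)] For each $u,w$, only finitely many turns $t_v(u,w)$ are large.
\end{itemize}
\end{definition}

One should picture the cusps as vertices of a tree, with $\pi_v$ numbering the branches at $v$. Call $v$ a \emph{center} of a triple if $\pi_v$ takes three different values on it. By (C2), a triple has at most one center. Indeed, if $v\ne v'$ were centers, then $\pi_v(v')$ would differ from the value of $\pi_v$ at two points of the triple. Both would then have the same value under $\pi_{v'}$ as $v$.

\section{Ordering the cusps}\label{sec:order}

\begin{prop}\label{prop:order}
There is an ordering of the cusps with the following properties.
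\begin{itemize}
\item[(O1)] It induces the given circular order on each $V_\lambda$.
\item[(O2)] Incomparable leaves have disjoint, unlinked sets of cusps.
\item[(O3)] The $\ell_v$-orbits in $V\setminus\{v\}$ are increasing and unbounded in both directions.
\item[(O4)] Let $\lambda_1\le\lambda\le\lambda_2$ be leaves in $L_v$, and let $u_i\in V_{\lambda_i}\setminus\{v\}$. If $u_2\le u_1$, then some $u\in V_\lambda\setminus\{v\}$ satisfies $u_2\le u\le u_1$.
\end{itemize}
\end{prop}

We first unroll the circular orders. The sets $L_v$ are subtrees covering $L$. Thus pairwise intersecting ones, finite in number, have a common level, and their intersection graph is connected and chordal. So the nerve of this cover is contractible.

The circular orders define a $2$-cocycle $\mathrm{or}$ on the nerve, with values $\pm1$. If $m_0$ is any antisymmetric $1$-cochain with values $\pm\frac12$, then $\frac12\mathrm{or}-dm_0$ is an integral cocycle. Hence $\frac12\mathrm{or}=dm$ for an antisymmetric $m$ with values in $\frac12+\Z$. Put $m(u,u)=0$, $X=V\times\Z$ and $X_\nu=V_\nu\times\Z$. Order $X_\nu$ by
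\[
(u,i)<(w,j)\iff j-i+m(u,w)>0.
\]
These are total orders, they agree on overlaps, and they induce the circular orders.

For $g\in\Gamma$, the integral cocycle $g^*m-m$ is a coboundary. So $g$ lifts to a bijection of $X$ respecting all these orders, uniquely up to a shift. Since $H^2(\Gamma;\Z)=0$, the lifts can be chosen to form an action.

Write $x\preceq y$ if there is a \emph{chain} $x=x_0,\dots,x_k=y$ in which each $x_i\le x_{i+1}$ holds in some $X_\nu$.

\begin{lemma}\label{lem:chain}
\begin{enumerate}
\item The relation $\preceq$ is a partial order that restricts to the given order on each $X_\nu$. For any $x,y$, we have $x\preceq y+k$ for large $k$.
\item A chain from $X_\nu$ to $X_{\nu'}$ meets $X_{\nu''}$ for every level $\nu''$ on the path from $\nu$ to $\nu'$.
\item Let $x$ lie over $v$, and let $\nu,\nu'\in L_v$. If $z\in X_\nu$ and $x\prec z$, then some $z'\in X_{\nu'}$ satisfies $x\prec z'\prec z$. The same holds with the inequalities reversed.
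\end{enumerate}
\end{lemma}

\begin{proof}
A cycle of strict inequalities of length at least four has a chord, which gives a shorter cycle. A cycle of length at most three lies in one $X_\nu$, which is impossible. With connectedness of the nerve, this proves (1). For (2), the union of the subtrees along a chain is connected.

For (3), we may take $\nu,\nu'$ to be leaves. By Lemma~\ref{lem:leaf}(1), the interval between them is covered by finitely many sets $L_w$ with $w\neq v$, with consecutive ones overlapping. Replacing $w$ by $\ell_v^kw$ does not change $L_w\cap L_v$. By the same lemma, we can make these replacements in turn so that the lifts to $(x,x+1)$ form a decreasing chain below $z$.
\end{proof}

A \emph{cut} of $X_\nu$ is a nonempty proper initial segment. For $\nu\le\nu'$ and cuts $D\subset X_\nu$, $D'\subset X_{\nu'}$, define
\begin{align*}
\up(D)&=\{y\in X_{\nu'}: y\preceq x\text{ for some }x\in D\},\\
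\dn(D')&=X_\nu\setminus\{x: y\preceq x\text{ for some }y\in X_{\nu'}\setminus D'\}.
\end{align*}
By Lemma~\ref{lem:chain}(1), these are cuts. By Lemma~\ref{lem:chain}(2), each operation is compatible with composition. They are monotone, commute with the shift, and satisfy
\begin{equation}\label{eq:adj}
\up(D)\subset D'\iff D\subset\dn(D').
\end{equation}
We \emph{transport} a cut along a reduced path by applying $\up$ on rising segments and $\dn$ on falling ones. If $\eta$ is a germ of $\lambda$, a cut of $X_\eta$ \emph{comes from} $\lambda$ if it is the transport of a cut of $X_\lambda$. For $\eta=\lambda^+$, such a cut has a cofinal subset in $X_\lambda$. For $\eta=\lambda^-$, its complement has a coinitial subset in $X_\lambda$.

\begin{lemma}\label{lem:corner}
Let distinct leaves $\lambda,\lambda'$ share the germ $\eta$. No cut of $X_\eta$ comes from both. There are no cuts $D_1\subset D_1'\subset D_2\subset D_2'\subset D_1+1$ with $D_i$ coming from $\lambda$ and $D_i'$ from $\lambda'$.
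\end{lemma}

\begin{proof}
A cut coming from both would give a bounded, strictly monotone, infinite sequence alternating between $X_\lambda$ and $X_{\lambda'}$. Four consecutive terms would lie within one period, contrary to Lemma~\ref{lem:leaf}(2).

In the second situation, all four inclusions are therefore strict. The four successive differences contain points that alternate between $X_\lambda$ and $X_{\lambda'}$. This gives the same contradiction.
\end{proof}

For $x$ over $v$ and $\nu\in L_v$, let $s_x(\nu)=\{z\in X_\nu:z\le x\}$. By Lemma~\ref{lem:chain}(3), these cuts are transports of each other. Extend $s_x$ to all levels by transport from any one of them.

\begin{lemma}\label{lem:nocross}
For $x,y\in X$, either $s_x\subset s_y$ at every level, or $s_y\subset s_x$ at every level.
\end{lemma}

\begin{proof}
Choose leaves with $x\in X_\lambda$ and $y\in X_{\lambda'}$, and consider the path from $\lambda$ to $\lambda'$. The cut $s_x$ is transported forward along it, and $s_y$ backward. By \eqref{eq:adj}, the truth of $s_x\subset s_y$ is constant on each rising segment. Likewise the truth of $s_y\subset s_x$ is constant on each falling segment. Cuts at one level are nested, so one of the two inclusions holds throughout each segment.

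At a corner the two cuts differ, by Lemma~\ref{lem:corner}. Thus the same inclusion holds along the whole path. At any other level, both cuts are transported from the same point of the path, and transport preserves inclusion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
Declare $x\le y$ if $s_x\subset s_y$ everywhere. This is a total preorder, invariant under $\Gamma$ and the shift. It induces the given order on each $X_\nu$. So it extends $\preceq$, the shift has unbounded orbits, and (O1) holds.

Let $x$ lie over $v$, and let $y\neq x$. We claim that each $X_\lambda$ with $\lambda\in L_v$ has a point strictly between $x$ and $y$. With Lemma~\ref{lem:leaf}(1), this gives antisymmetry and (O3). By Lemma~\ref{lem:chain}(3), the claim holds if $y\in X_\nu$ for some $\nu\in L_v$.

Otherwise, the path from a level of $y$ enters the unbounded line $L_v$ at a germ $\eta$. This germ is shared by leaves $\lambda'\notin L_v$ and $\lambda''\in L_v$, and $s_y(\eta)$ comes from $\lambda'$. By Lemmas~\ref{lem:chain}(3) and~\ref{lem:leaf}(2), there are $z_-<x<z_+$ in $X_{\lambda''}$ with no point of $X_{\lambda'}$ between $z_-$ and $z_+$. So $s_y(\eta)$ contains $z_+$ or omits $z_-$. In the first case $y>z$ for all $z\in X_\eta$ below $z_+$. In the second case $y<z_-$. Lemma~\ref{lem:chain}(3) now proves the claim.

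The path between incomparable leaves has a corner. Four linked cusps would give cuts at that corner which contradict Lemma~\ref{lem:corner}. This proves (O2).

For (O4), lift $u_i$ to $x_i\in(x,x+1)$. Then $x_2\in s_{x_1}(\lambda_2)=\up(s_{x_1}(\lambda_1))$, so $x_2\preceq x_1$. Apply Lemma~\ref{lem:chain}(2).
\end{proof}

\section{Constructing the crown}\label{sec:crown}

\begin{prop}\label{prop:crown}
The ordering of Proposition~\ref{prop:order} has a crown of slope $\delta\ne\ell$.
\end{prop}

An \emph{arc} is a triple $(\Sigma,v,z)$, where $\Sigma$ is a lift of $S$ and $v,z\in V_\Sigma$ are distinct. Its \emph{type} is its $\Gamma$-orbit. Let $v,u,u'$ be distinct cusps. The angle at $v$ between $u$ and $u'$ is \emph{thick} if there is a finite set of types with this property: for all large $k$, some arc $(S_k(v),v,z)$ of one of these types has $z$ strictly between $u$ and $u'$ in $V\setminus\{v\}$.

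\begin{lemma}\label{lem:thick}
Three distinct cusps have at most one thick angle.
\end{lemma}

\begin{proof}
Suppose that the angles of $u,v,v'$ at $v$ and at $v'$ are thick. For each large $k$ we get arcs $(S_k(v),v,z_k)$ and $(S_k(v'),v',z'_k)$ with linked endpoints. Lifts of equal height are equal or incomparable, so (O2) gives $S_k(v)=S_k(v')$.

A compact arc in $S_0$ meets only finitely many $\pi_1(S)$-translates of another. So our linked pairs of arcs lie in finitely many $\Gamma$-orbits. Some $g$ therefore carries the pair at one height to the pair at another. It is nontrivial and fixes both $v$ and $v'$, contradicting malnormality.
\end{proof}

Fix the cusp $v$ stabilized by $P$. Write $S_k=S_k(v)$, and choose $w\in V_{S_0}\setminus\{v\}$. By (O3), the action of $P$ on $V\setminus\{v\}$ has a translation number homomorphism $T:P\to\mathbb R$ with $T(\ell)=1$. If $T(\gamma)>0$, the $\gamma$-orbits are increasing and unbounded in both directions. If $T(\gamma)=0$, they are bounded.

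\begin{lemma}\label{lem:rational}
The number $T(\mu)$ is rational.
\end{lemma}

\begin{proof}
Suppose not. Put $h(u)=\sup\{T(\gamma):\gamma w\le u\}$. This function is nondecreasing, and $h(\gamma u)=h(u)+T(\gamma)$. The values $T(\gamma)$ with $\phi(\gamma)>0$ are dense, as are those with $\phi(\gamma)<0$. So (O4) shows that $h(V_{S_0}\setminus\{v\})$ is dense.

Let $h(u)<h(u')$. Choose a finite set $F\subset V_{S_0}\setminus\{v\}$ such that $h(F)+\Z$ meets every open interval of length $h(u')-h(u)$. For every $k$, some $\mu^k\ell^jz$ with $z\in F$ lies between $u$ and $u'$. So this angle is thick. By Lemma~\ref{lem:thick}, the translates of $h$ to all cusps satisfy (C2). In particular, each triple has at most one center for them.

Lift an ideal triangulation of $S$ to $S_0$. Modulo $\ell$, only finitely many edges end at $v$. Also, only finitely many triangles have center $v$ modulo $\ell$, because an element carrying one to another fixes $v$.

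A vertex $z\ne v$ that is not adjacent to $v$ is the far vertex of a triangle whose other two vertices are reached earlier from $v$. Either this triangle has center $v$, or $h(z)$ equals the value at one of those two vertices. By induction, $h(V_{S_0}\setminus\{v\})$ is finite modulo $\Z$. This contradicts density.
\end{proof}

Let $\delta$ generate $\ker T$, with $a=\phi(\delta)>0$. It is a primitive class different from $\pm\ell$.

\begin{lemma}\label{lem:cut}
There is a $\delta$-invariant cut $\xi$ of $V\setminus\{v\}$ such that the angle between any $u\in\xi$ and any $u'\notin\xi$ is thick.
\end{lemma}

\begin{proof}
Each sequence $\delta^kz$ is bounded, and it is strictly monotone by malnormality. Put
\[
\xi(z)=\{u: u<\delta^kz\text{ for all large }k\}.
\]
This is a $\delta$-invariant cut, and it is nondecreasing in $z$.

Let $F\subset V\setminus\{v\}$ be finite, and let $j>|F|$. Since $\delta^jw<\ell w$, repeated use of (O4) gives $z_i\in V_{S_i}$ with
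\[
\delta^jw=z_{ja}\le z_{ja-1}\le\dots\le z_0=\ell w.
\]
The set $\xi(z_i)\cap F$ changes at most $|F|$ times, so it is constant on some $a$ consecutive indices.

The $\delta$-invariant cuts between $\xi(w)$ and $\xi(\ell w)$ form a compact subset of $\{0,1\}^{V\setminus\{v\}}$. So one of them, $\xi$, has the following property. For every finite $F$, there are cusps $z_i\in V_{S_i}$, for $a$ consecutive indices $i$, with $\xi(z_i)\cap F=\xi\cap F$.

Take $F=\{u,u'\}$. Then $u<\delta^kz_i<u'$ for all large $k$. The arcs $(S_{i+ka},v,\delta^kz_i)$ have finitely many types and realize all large heights.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crown}]
Choose a basis $\gamma,\delta$ of $P$ with $T(\gamma)>0$. Let $\pi_v(u)$ be the least $d$ with $u\in\gamma^d\xi$, and translate $\pi_v$ to the other cusps. Then (C1) holds, and (C2) follows from Lemmas~\ref{lem:thick} and~\ref{lem:cut}. It remains to prove (C3).

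Each \emph{sector} $D_d=\pi_v^{-1}(d)$ contains a point of $Pw$ and is $\delta$-invariant. So it contains cusps of $S_k$ for arbitrarily large positive and negative $k$.

We claim that $D_d$ meets $V_\lambda$ for every leaf $\lambda\in L_v$. If not, then $D_{d-1}$ misses $V_{\lambda'}$, where $\lambda'=\gamma^{-1}\delta^k\lambda$ and $k$ is so large that $\lambda'>\lambda$. Take $y\in D_{d-1}$ on a leaf of $L_v$ above $\lambda'$, and $x\in D_d$ on one below $\lambda$. By (O4), some $z\in V_\lambda$ satisfies $y\le z\le x$, and so $z\in D_{d-1}$. By (O4) again, some $z'\in V_{\lambda'}$ satisfies $y\le z'\le z$. Then $z'\in D_{d-1}$, a contradiction.

Thus every leaf of $L_v$ contains a path from $v$ to a cusp in $D_0$. Such paths persist in nearby leaves, and $\delta$ acts cocompactly on $L_v$. So they can be chosen with diameter at most a constant $C$. By equivariance, the same $C$ works for all sectors at all cusps.

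Now let $u,u'\in V_\lambda$ for a leaf $\lambda$, and join them by a compact path $\beta\subset\lambda$. Suppose $t_y(u,u')$ is large, so that a whole sector at $y$ lies between $u$ and $u'$.

If $y\notin V_\lambda$, then $S_k(y)$ is incomparable with $\lambda$ for all large $k$, or for all very negative $k$. Indeed, $L_y$ is unbounded, so otherwise $\lambda$ would lie between two of its leaves. The sector contains a cusp of such a leaf, which contradicts (O2).

So $y\in V_\lambda$. A path in $\lambda$ of diameter at most $C$ runs from $y$ to a cusp of the sector, and it must cross $\beta$. Only finitely many cusps come within distance $C$ of $\beta$. This proves (C3) for $u,u'$.

Finally, if (C3) holds for $u,u'$ and for $u',u''$, it holds for $u,u''$. This is because turns add, and both summands and their sum can be nonzero only at a center. The nerve is connected, so (C3) holds for all pairs.
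\end{proof}

\section{Folding and orderable fillings}\label{sec:fill}

This section uses only the axioms for an ordering and a crown.

\begin{theorem}\label{thm:criterion}
Suppose the cusps have an ordering with a crown of slope $\delta$. Let $\alpha$ be a slope, and put $n=\Delta(\alpha,\delta)$.
\begin{enumerate}
\item If $n\ge2$, then $\pi_1(M(\alpha))$ is nontrivial.
\item If $n\ge3$ and $n>\Delta(\alpha,\ell)$, then $\pi_1(M(\alpha))$ has a nontrivial left-orderable quotient.
\end{enumerate}
\end{theorem}

Orient $\alpha$ so that $\alpha_v$ raises $\pi_v$ by $n$. Let $N$ be generated by all the $\alpha_v$, so that $\pi_1(M(\alpha))=\Gamma/N$.

Say that $v$ is \emph{between} $u$ and $w$ if $t_v(u,w)\neq0$. In that case (C2) gives $\pi_u(v)=\pi_u(w)$. It also shows that the other cusps between $u$ and $w$ are those between $u$ and $v$ and those between $v$ and $w$, with the same turns. In particular, the cusps between $u$ and $w$ are linearly ordered. Put
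\[
\kappa(u,w)=\sum_v\max\{|t_v(u,w)|-1,\,0\},
\]
which is finite by (C3). For $v\notin\{u,w\}$ we have
\begin{equation}\label{eq:kappa}
\begin{aligned}
\kappa(u,w)&=\kappa(u,v)+\kappa(v,w)+|t_v(u,w)|-1&&\text{if }t_v(u,w)\ne0,\\
\kappa(u,w)&\le\kappa(u,v)+\kappa(v,w)+1&&\text{if }t_v(u,w)=0.
\end{aligned}
\end{equation}
The second line holds because a triple has at most one center.

\subsection{Folding}

The argument here is a form of ping-pong for rotating families; compare \cite{dgo}. Fix a base cusp $o$. Put $t_v(w)=t_v(o,w)$ for $v\ne o$, put $t_o(w)=\pi_o(w)$ for $w\neq o$, and put $t_o(o)=0$. Let $R=\Z\cap(-n/2,n/2]$. Call $w$ \emph{bad at $v$} if $t_v(w)\notin R$. To \emph{correct $w$ at $v$} is to apply the power of $\alpha_v$ that brings $t_v(w)$ into $R$.

\begin{lemma}\label{lem:pingpong}
Let $n\geq2$, and let $W$ be a set of cusps, none bad at another. Then the $\alpha_v$ with $v\in W$ freely generate a free group $N_W$. If $g\in N_W$ and $w,gw\in W$, then $g\in\langle\alpha_w\rangle$.
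\end{lemma}

\begin{proof}
Let $Y_v$ be the set of cusps bad at $v$. If $v\ne v'$ lie in $W$ and $w\in Y_{v'}$, then $v'$ is between $v$ and $w$. So $t_v(w)=t_v(v')\in R$. Hence the sets $Y_v$ with $v\in W$ are disjoint from each other and from $W$.

A nonzero power of $\alpha_v$ sends $V\setminus(Y_v\cup\{v\})$ into $Y_v$. So a reduced word $\alpha_{v_j}^{k_j}\cdots\alpha_{v_1}^{k_1}$ sends $W\setminus\{v_1\}$ into $Y_{v_j}$. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:normal}
Let $n\ge3$, and let $W$ be the set of cusps that are bad nowhere. Finitely many corrections at cusps of $W$ carry any cusp into $W$. Consequently $N=N_W$.
\end{lemma}

\begin{proof}
Since $0,\pm1\in R$, a cusp $w$ is bad at only finitely many cusps. The first such cusp $v$, counting from $o$, lies in $W$. Correct $w$ there.

If $v=o$, or if the new turn is nonzero, then $\kappa(o,w)$ does not increase and the number of bad places drops. Otherwise the old turn had absolute value at least $n$, and $\kappa(o,w)$ drops by at least $n-2$, by \eqref{eq:kappa}. So the process ends. It follows that every $\alpha_w$ lies in $N_W$.
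\end{proof}

\begin{lemma}\label{lem:two}
If $n=2$, every finitely generated subgroup of $N$ is free.
\end{lemma}

\begin{proof}
It suffices to treat a group generated by the $\alpha_v$ with $v$ in a finite set $F\ni o$. Write $\kappa(w)=\kappa(o,w)$. Among the sets $F\ni o$ that give this group, minimize first $|F|$ and then $\sum_{w\in F}\kappa(w)$.

Correcting $w\in F$ at $v\in F$ preserves the group, and by \eqref{eq:kappa} it does not increase $\kappa(w)$. So it preserves $\kappa(w)$, and $F$ remains minimal. Say that $v$ \emph{precedes} $w$ if $v=o\neq w$ or $v$ is between $o$ and $w$. This is a partial order, and it implies $\kappa(v)\le\kappa(w)$.

Using corrections, we enlarge a subset $A\subset F$ with two properties:
\begin{itemize}
\item[(i)] no element of $F$ is bad at an element of $A$;
\item[(ii)] if $u\in A$ and $w\in F\setminus A$, then $\kappa(u)\le\kappa(w)$ and $w$ does not precede $u$.
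\end{itemize}
When $A=F$, Lemma~\ref{lem:pingpong} finishes the proof. Begin with $A=\{o\}$, after correcting everything at $o$.

Given $A$, choose $v\in F\setminus A$ with least $\kappa(v)$ and preceded by no element of $F\setminus A$. Put $A'=A\cup\{v\}$. No element of $A'$ is bad at another. We need only deal with each $w\in F\setminus A'$ that is bad at $v$.

If $t_v(w)$ is odd, correct $w$ at $v$. Then $v$ lies between $w$ and every element of $A$, so (i) and (ii) hold for $w$ and $A'$.

If $t_v(w)$ is even, then $\kappa(w)>\kappa(v)$, so (ii) holds after any corrections. Correct $w$ at elements of $A'$ for as long as possible. Suppose this never ends. Let the $i$-th correction occur at $v_i$ and produce $w_i$.

The cusp $w_i$ is bad at $v_{i+1}$ and $v_i$ is not, so $v_{i+1}$ is between them, with some turn $\tau_i\neq0$. By \eqref{eq:kappa},
\[
\kappa(v_{i+1},w_{i+1})=\kappa(v_{i+1},w_i)\le\kappa(v_i,w_i)-|\tau_i|+1.
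\]
So $|\tau_i|=1$ for large $i$. An odd turn stays nonzero after a correction. Thus $v_{i+1}$ is between $v_i$ and $w_{i+1}$, and hence between $v_i$ and $v_{i+2}$. By (C2), the $v_i$ are then eventually all distinct. This is impossible, since $A'$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(1)]
By the three lemmas, every finitely generated subgroup of $N$ is free. Since $\Gamma$ contains $\Z^2$, we have $N\ne\Gamma$.
\end{proof}

\subsection{Reordering}

Assume the hypotheses of Theorem~\ref{thm:criterion}(2). If $\alpha=\ell$, then $\phi$ gives the quotient. So assume $0<|\phi(\alpha)|<n$, noting that $|\phi(\alpha)|=\Delta(\alpha,\ell)$.

Each $\gamma\in P_v$ shifts the lifts of $v$ in $X$ by an integer $\tau(\gamma)$. Composing the action of every $g\in\Gamma$ with the shift by $k\phi(g)$ adds $k\phi(\alpha)$ to $\tau(\alpha_v)$. We can therefore arrange that $\tau(\alpha_v)=-\theta n$ with $0<\theta<1$.

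Let $E_v$ be the set of pairs $(d,x)$, where $d\in\Z$ and $x$ lies over $v$. Such a pair labels the part of $(x,x+1)$ lying over $\pi_v^{-1}(d)$. So $\Gamma$ acts on $E=\bigsqcup_vE_v$. Fix $v$ and a lift $x_0$, and put
\[
H(d,x_0+i)=i+\theta d.
\]
An element $\gamma\in P_v$ adds $\tau(\gamma)+\theta\,(\gamma\cdot\delta)$ to $H$. This is zero for $\alpha_v$, and it is nonzero when $\gamma\cdot\delta=1$. Hence the infinite cyclic group $P_v/\langle\alpha_v\rangle$ acts freely on the values of $H$.

We can now break ties. Choose one level set of $H$ on $E_v/\langle\alpha_v\rangle$ from each orbit, order it arbitrarily, and translate. This gives a $P_v$-invariant total order on $E_v/\langle\alpha_v\rangle$ refining $H$. Translate it to the other cusps. We regard it as a preorder $\le$ on $E_v$, whose equivalence classes are the $\alpha_v$-orbits. Since $0<\theta<1$,
\begin{equation}\label{eq:interleave}
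(d,x)<(d+1,x)<(d,x+1).
\end{equation}

Call a pair of cusps \emph{reduced} if none of its turns is a nonzero multiple of $n$. Call it \emph{straight} if none is large. For a straight pair $u\ne w$ and $e\in E_u$, let $x_w(e)$ be the lift $x$ of $u$ determined by
\[
(\pi_u(w),x-1)<e\le(\pi_u(w),x).
\]
Let $y$ be the greatest lift of $w$ below $x_w(e)$, and put $\sigma_{uw}(e)=(\pi_w(u),y)\in E_w$.

For a reduced pair $u\neq w$ with large turns at $v_1,\dots,v_k$, in this order, put $\sigma_{uw}=\sigma_{v_kw}\circ\dots\circ\sigma_{uv_1}$. These maps are $\Gamma$-equivariant and constant on $\alpha_u$-orbits. Their values have first coordinate $\pi_w(u)$.

\begin{lemma}\label{lem:sigma}
Let $u\ne w$ be a reduced pair, and let $e\in E_u$ and $e'\in E_w$.
\begin{enumerate}
\item If $v$ is between $u$ and $w$, then $\sigma_{uw}=\sigma_{vw}\sigma_{uv}$.
\item We have $\sigma_{uw}(e)<e'$ if and only if $e\le\sigma_{wu}(e')$. For a straight pair, both are equivalent to $x_w(e)<x_u(e')$.
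\end{enumerate}
\end{lemma}

\begin{proof}
For (1), it suffices to treat a straight pair. Put $x=x_w(e)=x_v(e)$, and write $\sigma_{uv}(e)=(d,y)$, so that $y<x<y+1$.

If $\pi_v(w)=d+1$, then \eqref{eq:interleave} gives $x_w(d,y)=y$. Since $\pi_v$ is nondecreasing, no lift of $w$ lies between $y$ and $x$. If $\pi_v(w)=d-1$, then $x_w(d,y)=y+1$, and no lift of $w$ lies between $x$ and $y+1$. In both cases $\sigma_{vw}(d,y)=\sigma_{uw}(e)$.

For a straight pair, (2) is immediate from the definitions. Otherwise, let $v$ have a large turn. Induction on the number of large turns gives
\[
\sigma_{uw}(e)<e'\iff\sigma_{uv}(e)\le\sigma_{wv}(e')\iff\sigma_{uv}(e)<\sigma_{wv}(e')\iff e\le\sigma_{wu}(e').
\]
For the middle step, the first coordinates of the two elements are incongruent modulo $n$, so they lie in different $\alpha_v$-orbits.
\end{proof}

For a reduced pair $u\neq w$, write $e\lhd e'$ if $\sigma_{uw}(e)<e'$. By Lemma~\ref{lem:sigma}(2), exactly one of $e\lhd e'$ and $e'\lhd e$ holds. For $u=w$, let $\lhd$ be $<$. If $v$ is between $u$ and $w$, the lemma also gives
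\begin{equation}\label{eq:project}
e\lhd e'\iff\sigma_{uv}(e)\lhd e'\iff\sigma_{uv}(e)<\sigma_{wv}(e').
\end{equation}

\begin{lemma}\label{lem:transitive}
If $u_1,u_2,u_3$ are pairwise reduced and $e_i\in E_{u_i}$, then $e_1\lhd e_2\lhd e_3\lhd e_1$ is impossible.
\end{lemma}

\begin{proof}
We induct on $\sum_{i<j}\kappa(u_i,u_j)$, relabeling cyclically as needed. The claim is clear if the three cusps coincide. If $u_1\neq u_2=u_3$, a cycle gives
\[
\sigma_{u_1u_2}(e_1)<e_2<e_3\le\sigma_{u_1u_2}(e_1).
\]
If $u_2$ is between $u_1$ and $u_3$, it gives
\[
\sigma_{u_1u_2}(e_1)<e_2\le\sigma_{u_3u_2}(e_3)<\sigma_{u_1u_2}(e_1).
\]
Both are impossible.

So assume the cusps are distinct and none is between the others. Then $x_{u_j}(e_i)$ does not depend on $j\neq i$. If all three pairs are straight, a cycle gives a cycle in $X$, by Lemma~\ref{lem:sigma}(2).

Otherwise some pair has a large turn at a cusp $v$. If $v$ is a center, \eqref{eq:project} gives a cycle in $E_v$. If not, we may assume $v$ is between $u_1$ and each of $u_2,u_3$. By \eqref{eq:project}, replacing $e_1$ by $\sigma_{u_1v}(e_1)$ gives a cycle over the reduced triple $v,u_2,u_3$. Its sum is smaller, by \eqref{eq:kappa}.
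\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(2)]
We show that $\lhd$ descends to a total order on $E/N$. Let $e\in E_u$ and $e'\in E_w$, with $u,w$ reduced. Replace $e'$ by $\alpha_v^ke'$, where $v$ is $u$, or $w$, or a cusp between them. The new pair is reduced, and the truth of $e\lhd e'$ is unchanged. For $v\in\{u,w\}$, this holds because $\lhd$ is $\Gamma$-invariant and depends only on the $\alpha_u$-orbit of $e$ and the $\alpha_w$-orbit of $e'$. In the remaining case it follows from \eqref{eq:project}.

Now suppose $g\in N$ and $u,gw$ is also reduced. Take $o=u$ in Lemma~\ref{lem:normal}. The corrections that carry $w$ and $gw$ into $W$ are replacements of the kind just described. By Lemma~\ref{lem:pingpong}, the two resulting elements of $E$ lie over one cusp $z$ and differ by a power of $\alpha_z$. Hence $e\lhd e'$ if and only if $e\lhd ge'$. So the relation between two $N$-orbits is the same for all representatives lying over a reduced pair.

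Any three $N$-orbits have representatives over $W$. Any two cusps of $W$ form a reduced pair, since two elements of $R$ differ by less than $n$. So distinct orbits are comparable in exactly one way, and Lemma~\ref{lem:transitive} gives transitivity.

Thus $\Gamma/N$ acts on the totally ordered set $E/N$. The action is nontrivial, because $P_v$ moves the subset $E_v/\langle\alpha_v\rangle$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Combine Propositions~\ref{prop:order} and~\ref{prop:crown} with Theorem~\ref{thm:criterion}. Write $\delta=\mu^a\ell^b$ with $a\geq1$. The slope $p/q$ has distance $|aq-bp|$ from $\delta$ and distance $|p|$ from $\ell$. So the inequality holds when $p/q$ is small and nonzero. At most three fillings are reducible \cite{gl96}, and \cite{brw} applies to the others.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
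The surgeries are irreducible, so it suffices to find a nontrivial left-orderable quotient. This is clear for $r=0$.

For torus knots and $0<|r|<1$, the surgeries are Seifert-fibered and are not $L$-spaces, so they are left-orderable \cite[Theorem 4]{bgw}. Cable and composite knots have a companion with nonzero winding number and smaller genus. They follow by induction from Lemma~\ref{lem:satellite}.

Every other knot exterior satisfies the hypotheses of Theorem~\ref{thm:general}. The meridional filling is simply connected, so Theorem~\ref{thm:criterion}(1) gives $|b|=\Delta(\mu,\delta)\le1$. If $r=p/q$ with $p\ne0$ and $q>2|p|$, then
\[
\Delta(r,\delta)=|aq-bp|\ge q-|p|>|p|.
\]
The distance is at least $3$ unless $r=\pm1/3$, so Theorem~\ref{thm:general} covers every other slope. For these two slopes we use the theorem of Boyer--Gordon--Hu \cite{jsj} that $S^3_{1/q}(K)$ is left-orderable for every nontrivial $K$ and $|q|\ge3$.
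\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibered}]
Torus knots were treated above. A fibered satellite has a fibered companion and nonzero winding number \cite{hms}, and passing to companions terminates. So by Lemma~\ref{lem:satellite} we may assume $K$ is hyperbolic. We may also assume $r=p/q\neq0$.

Use the fibration as the longitudinal foliation. Every lifted leaf meets every cusp, so the circular order on $V$ is the one on the ideal boundary of the fiber. The slope $\delta$ has translation number zero there, so it is the degeneracy slope $1/c$ of the monodromy. By a theorem of Gabai \cite[Theorem 4.5]{kr}, either $c=0$, or $c=\pm1/a$ for an integer $a\ge2$.

If $c=0$, then $\Delta(r,\delta)>|p|$ exactly when $|r|<1$. If $c=1/a$, this holds exactly when $r<a/2$. The case $c<0$ is the mirror image.

For these slopes $\Delta(r,\delta)\ge2$, so the surgered manifold has a pseudo-Anosov flow \cite{fried} and is irreducible. If $\Delta(r,\delta)\ge3$, apply Theorem~\ref{thm:general}. Otherwise $|p|=1$, and the manifold is an integral homology sphere. Its group acts faithfully on the circle at infinity of the flow \cite{cd,fenley}. This action lifts to the line because the second cohomology vanishes.
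\end{proof}

\section{Examples and further questions}\label{sec:examples}

\subsection{Pretzel knots and $L$-space knots}

For the $(-3,3,2n+1)$-pretzel knots, Wang \cite{wang} obtains intervals $(0,a_n)$ with unspecified $a_n>0$. Theorem~\ref{thm:main} gives $(-1/2,1/2)$ for every $n$. It also covers the $(-3,5,7)$-pretzel knot. That knot has trivial Alexander polynomial, and by the computation in \cite{wang} its capped complement has no real place. So neither Wang's criterion nor the criteria based on Alexander roots apply to it.

\medskip

A hyperbolic knot with a positive $L$-space surgery is fibered with $c>0$; see \cite{recal}. By Theorem~\ref{thm:fibered}, all its surgeries of slope $r<1$ are left-orderable. If $c=1/(4g-2)$, where $g$ is the genus, we get all $r<2g-1$, which is the whole non-$L$-space range. For the $(-2,3,7)$-pretzel knot, $c=1/18$ and we recover the range $r<9$ of Zhao \cite{zhao}. Nie \cite{nie} showed that no surgery with $r\ge9$ is left-orderable. So the bound $1/(2c)$ is attained.

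\subsection{Further problems}

Let $K\subset S^3$ have malnormal peripheral subgroup, and consider the inequality in the proof of Theorem~\ref{thm:main}. If $\delta$ is not the slope $\pm1$, it shows that every slope in $(-1,1)$ is left-orderable, except possibly $\pm1/2$. If $\delta$ is the slope $1$, it gives $(-1,1/2)$, and symmetrically for $-1$. So the slopes $\delta=\pm1$ are the only obstruction to $(-1,1)\setminus\{\pm1/2\}$.

\begin{question}
For a nonfibered knot in $S^3$, can the longitudinal foliation always be chosen so that $\delta$ is not the slope $\pm1$?
\end{question}

The absence of holonomy on $\partial M$ was used in Lemmas~\ref{lem:leaf}(1) and~\ref{lem:chain}(3), which lead to $\delta\neq\ell$.

\begin{question}
Does Theorem~\ref{thm:general} hold without the assumption that the foliation meets the boundary in circles?
\end{question}

\begin{thebibliography}{99}\small
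\bibitem{bg} V. Bludov and A. Glass, \emph{Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup}, Proc. London Math. Soc. 99 (2009).
\bibitem{jsj} S. Boyer, C. Gordon and Y. Hu, \emph{JSJ decompositions of knot exteriors, Dehn surgery and the $L$-space conjecture}, arXiv:2307.06815.
\bibitem{recal} S. Boyer, C. Gordon and Y. Hu, \emph{Recalibrating $\mathbb R$-order trees and $\mathrm{Homeo}_+(S^1)$-representations of link groups}, arXiv:2306.10357.
\bibitem{bgw} S. Boyer, C. Gordon and L. Watson, \emph{On $L$-spaces and left-orderable fundamental groups}, Math. Ann. 356 (2013).
\bibitem{brw} S. Boyer, D. Rolfsen and B. Wiest, \emph{Orderable 3-manifold groups}, Ann. Inst. Fourier 55 (2005).
\bibitem{cal} D. Calegari, \emph{Foliations and the geometry of 3-manifolds}, Oxford University Press, 2007.
\bibitem{cd} D. Calegari and N. Dunfield, \emph{Laminations and groups of homeomorphisms of the circle}, Invent. Math. 152 (2003).
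\bibitem{cud} M. Culler and N. Dunfield, \emph{Orderability and Dehn filling}, Geom. Topol. 22 (2018).
\bibitem{dgo} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).
\bibitem{fenley} S. Fenley, \emph{Ideal boundaries of pseudo-Anosov flows and uniform convergence groups with connections and applications to large scale geometry}, Geom. Topol. 16 (2012).
\bibitem{fried} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983).
\bibitem{gabai} D. Gabai, \emph{Foliations and the topology of 3-manifolds III}, J. Differential Geom. 26 (1987).
\bibitem{gao} X. Gao, \emph{Orderability of homology spheres obtained by Dehn filling}, Math. Res. Lett. 29 (2022).
\bibitem{gl87} C. Gordon and J. Luecke, \emph{Only integral Dehn surgeries can yield reducible manifolds}, Math. Proc. Cambridge Philos. Soc. 102 (1987).
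\bibitem{gl96} C. Gordon and J. Luecke, \emph{Reducible manifolds and Dehn surgery}, Topology 35 (1996).
\bibitem{hw} P. de la Harpe and C. Weber, \emph{On malnormal peripheral subgroups of the fundamental group of a 3-manifold}, Confluentes Math. 6 (2014).
\bibitem{hz} C. Herald and X. Zhang, \emph{A note on orderability and Dehn filling}, Proc. Amer. Math. Soc. 147 (2019).
\bibitem{hms} M. Hirasawa, K. Murasugi and D. Silver, \emph{When does a satellite knot fiber?}, Hiroshima Math. J. 38 (2008).
\bibitem{kr} W. Kazez and R. Roberts, \emph{Fractional Dehn twists in knot theory and contact topology}, Algebr. Geom. Topol. 13 (2013).
\bibitem{lr} T. Li and R. Roberts, \emph{Taut foliations in knot complements}, Pacific J. Math. 269 (2014).
\bibitem{mosher} L. Mosher, \emph{Laminations and flows transverse to finite depth foliations}, preprint, 1996.
\bibitem{nie} Z. Nie, \emph{Left-orderability for surgeries on $(-2,3,2s+1)$-pretzel knots}, arXiv:1803.00076.
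\bibitem{os} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and rational surgeries}, Algebr. Geom. Topol. 11 (2011).
\bibitem{rss} R. Roberts, J. Shareshian and M. Stein, \emph{Infinitely many hyperbolic 3-manifolds which contain no Reebless foliation}, J. Amer. Math. Soc. 16 (2003).
\bibitem{wang} Y. Wang, \emph{Detected Seifert surfaces and intervals of left-orderable surgeries}, arXiv:2509.08127.
\bibitem{zhao} B. Zhao, \emph{Left-orderability in Dehn fillings of pseudo-Anosov mapping tori}, arXiv:2604.04629.
\bibitem{zung} J. Zung, \emph{Taut foliations, left-orders, and pseudo-Anosov mapping tori}, arXiv:2006.07706.
\end{thebibliography}

\end{document}
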